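\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fF}{\mathcal F}
\newcommand{\aA}{\mathcal A}
\newcommand{\dD}{\mathcal D}
\newcommand{\nN}{\mathcal N}
\newcommand{\mM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sd}{\mathsf d}
\newcommand{\sT}{\mathsf T}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[RDS and extensive attractors in infinite volume]{Random dynamical systems and extensive attractors for stochastic reaction--diffusion systems on $\RR^d$ with nonlinear multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
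\keywords{Stochastic PDEs, random dynamical systems, unbounded domains, space--time white noise, random attractors, entropy per unit volume}

\begin{document}

\begin{abstract}
We study the It\^o system
\[
\partial_tu=\Delta u+f(u)+\sigma(u)\xi
\]
on the whole of $\RR^d$. The Gaussian noise $\xi$ is white in time and homogeneous in space, and it may be space--time white noise if $d=1$. The coefficients are twice differentiable, and either they are globally Lipschitz or $f$ is a superlinear damping. We prove that the system generates a continuous random dynamical system which is covariant under translations. In the damped case there is a compact random attractor, on which perturbations travel at finite speed. Its $\eps$--entropy in a cube of side $R$ is at most of order $(R+\log\frac1\eps)^d\log\frac1\eps$, as for deterministic equations.
\end{abstract}

\maketitle

\section{Introduction}

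The subject of this paper is the It\^o system
\begin{equation}\label{spde}
\partial_tu=\Delta u+f(u)+\sigma(u)\xi,\qquad x\in\RR^d,\quad u(t,x)\in\RR^m,
\end{equation}
where the Gaussian noise $\xi$ is white in time and homogeneous in space. The model case is the stochastic heat equation on the real line with space--time white noise. For Lipschitz coefficients, the theory of Walsh \cite{Wal} and Dalang \cite{Dal} solves \eqref{spde} outside a null set which depends on the initial condition. We ask whether all solutions can be defined together, continuously in the initial condition, so that \eqref{spde} generates a random dynamical system \cite{Arn}. We also ask how large its attractor is.

\smallskip

For ordinary stochastic equations the first question is settled by Kolmogorov's continuity theorem and a perfection argument \cite{Kun,AS}. In infinite dimensions the answer can be negative even for linear equations \cite[Section 9.1.2]{DZ}. Our starting point is the work of Garrido-Atienza, Lu and Schmalfu{\ss} \cite{GLS}, who obtained a random dynamical system from a pathwise integral, for trace class fractional noise with $H\in(1/3,1/2]$. They need a bounded, smoothing diffusion coefficient and a generator with compact resolvent. Hesse and Neam\c tu \cite{HN} developed this approach by means of rough paths. For a local coefficient $\sigma(u(x))$ and space--time white noise on the circle, Hairer and Pardoux \cite{HP} constructed pathwise solutions locally in time. A global flow was obtained only recently, by Esquivel and Weber \cite{EW}, for the scalar Allen--Cahn equation on the circle with $\sigma\in C_b^5$. Esquivel and Schwarzfischer \cite{ES} used the comparison principle to prove a priori bounds for undamped scalar equations on a torus.

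\smallskip

On the whole space the heat semigroup is not compact. Moreover, in every time interval the noise is arbitrarily large somewhere, so there is no uniform local existence time. Hairer and Labb\'e \cite{HL} solved the linear equation pathwise on the line. Shen, Zhu and Zhu \cite{SZZ} treated a scalar nonlinear equation on the plane, for noises of regularity above $1-\sqrt5$; space--time white noise on the line has regularity below $-3/2$. The paper \cite{EW} also contains a priori bounds on the line, for damping stronger than cubic. Pathwise attractors on $\RR^d$ are known when the noise can be removed by a transformation, as in Bates, Lu and Wang \cite{BLW}. For nonlinear It\^o noise one has instead mean attractors \cite{Wan} or invariant measures \cite{AT}. To our knowledge, no flow was known for the model case with a nonlinear $\sigma$.

\smallskip

We prove that \eqref{spde} generates a continuous random dynamical system on the space of continuous functions of subpolynomial growth (Theorems \ref{tflow} and \ref{trds}). This holds for systems, in every dimension, and for all noises that satisfy the reinforced Dalang condition. The coefficients are $C^2$ and may be unbounded. We use no comparison principle and no monotonicity of $f$.

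When $f$ is a superlinear damping, we construct a compact random attractor which attracts the entire state space, and on which perturbations obey a linear light cone (Theorem \ref{tatt}). Such an attractor can have infinite dimension, so its size has to be measured per unit volume. For deterministic equations this was done by Collet and Eckmann \cite{CE1,CE2} and Zelik \cite{Zel}. Rougemont \cite{Rou} treated smooth additive forcing, in uniformly local spaces. We show that the deterministic entropy bounds remain true for \eqref{spde} (Theorem \ref{tent}). On a torus of side $L$ the same proof bounds the dimension of the attractor by $CL^d$ (Corollary \ref{ctorus}). We do not treat noise that is fractional in time, and we do not study differentiability of the flow.

\smallskip

Our proofs use only the It\^o integral. The main tool is an interior estimate for the stochastic convolutions of a finite family of solutions, which does not depend on the size of the family. It is proved by induction on the time scale. If the estimate holds on short intervals, then after a bounded number of them the heat kernel has squeezed the family, locally, close to a small subfamily. The later noise is independent of this subfamily, and a union bound gives the estimate on a longer interval. This combines the chaining idea of Kolmogorov and Dudley \cite{Tal} with the squeezing argument of Ladyzhenskaya \cite{Lad}. Barrier arguments then take us to infinite volume. Here we borrow the time--dependent exponential weights of \cite{HL}, and the local form of coming down from infinity of Moinat and Weber \cite{MW}.

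\smallskip

Section 2 fixes the hypotheses and collects three lemmas. The uniform estimate is proved in Section 3 and applied to families of solutions in Section 4. Sections 5 and 6 construct the flow and the cocycle. Section 7 deals with the attractor, and Section 8 gives examples, one of which shows that the entropy per unit volume is estimated with the right order.

\section{Preliminaries}

We write $B(x,r)$ for closed balls, $\la x\ra=1+|x|$, and $P_t=e^{t\Delta}$, with kernel $p_t$. The state space is the separable Fr\'echet space
\[
E=\Big\{h\in C(\RR^d,\RR^m):\ |h|_\eps:=\sup_x\la x\ra^{-\eps}|h(x)|<\infty\ \text{ for all }\eps>0\Big\}.
\]
It contains all bounded continuous functions. On bounded subsets of $E$, convergence means locally uniform convergence. Hence bounded, locally equicontinuous sets are relatively compact. We fix a countable set $\dD\subset C_c(\RR^d,\RR^m)$ which is dense in $E$.

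The noise has $m'$ independent centered Gaussian components with covariance $\delta(t-s)\Lambda(x-y)$. We realize it as the identity on $\Omega=\mathcal S'(\RR^{1+d})^{m'}$, with the cylindrical $\sigma$--algebra $\fF$ and its law $\PP$. The shifts $\vartheta_{t,y}\omega=\omega(\cdot+t,\cdot+y)$ are jointly measurable and preserve $\PP$. Let $\fF_{s,t}$ be the completed $\sigma$--algebra generated by the noise between the times $s$ and $t$, and $\fF_t=\fF_{-\infty,t}$. The following hypotheses are in force throughout.

\smallskip

{\bf (H1)} $\Lambda$ is a nonnegative, nonnegative definite tempered measure, and there is $\kappa\in(0,1/2]$ such that $\int p_t\,d\Lambda\le C_\Lambda t^{2\kappa-1}$ for $0<t\le1$.

\smallskip

{\bf (H2)} The maps $f:\RR^m\to\RR^m$ and $\sigma:\RR^m\to\RR^{m\times m'}$ are $C^2$, and their second derivatives grow at most polynomially. There are $q\ge1$ and $\mu\in[0,\kappa)$ such that
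\[
|Df(u)|\le C\la u\ra^{q-1},\qquad |D\sigma(u)|\le C\la u\ra^{\mu(q-1)}.
\]

{\bf (H3)} If $q>1$, then $f(u)\cdot u\le C-c|u|^{q+1}$ for some $c>0$.

\smallskip

Thus $q=1$ is the globally Lipschitz case. We put
\[
\eta=(\kappa-\mu)/6,\qquad a=1/(q-1)\ \text{ if }q>1,\qquad a=1\ \text{ if }q=1.
\]
Constants depend on $\Lambda$ only through $\kappa$ and $C_\Lambda$. The symbol $\pi(r)$ stands for any quantity $C\exp(-cr^{-\eta})$, where $C,c>0$ may change from line to line.

Let $\rho$ be a stopping time. A continuous adapted field $U$ \emph{solves} $\partial_tU=\Delta U+b+g\xi$ on $[s,\rho]\times B$, with $b,g$ predictable, if for all smooth $\phi$ with compact support in the interior of $B$
\[
\int(U(t)-U(s))\phi\,dx=\int_s^t\!\!\int(U\Delta\phi+b\phi)\,dx\,dr+\int_s^t\!\!\int\phi g\,\xi(dr,dx),\qquad s\le t\le\rho .
\]
A \emph{solution} of \eqref{spde} is an adapted process with continuous paths in $E$ which solves it in $\RR^d$. Stochastic convolutions are denoted by
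\[
Z_s[g](t,x)=\int_s^t\!\!\int p_{t-r}(x-y)g(r,y)\,\xi(dr,dy).
\]

We measure functions near $x$, on the time scale $\theta$, by
\[
\|v\|_{x,\theta}=\sup_ye^{-|y-x|/\sqrt\theta}|v(y)|.
\]
This norm increases with $\theta$, and for $0<t\le\theta$
\begin{equation}\label{norms}
\|v\|_{y,\theta}\le e^{|x-y|/\sqrt\theta}\|v\|_{x,\theta},\qquad \|P_tv\|_{x,\theta}+\sqrt t\,\|\nabla P_tv\|_{x,\theta}\le C\|v\|_{x,\theta}.
\end{equation}

\begin{lemma}\label{lgauss}
Let $g$ be bounded and predictable. Then $Z_s[g]$ has a continuous version. For $J=[s,s+\theta]$ with $\theta\le1$, for $z\in\RR^d$ and for $K,\lambda>0$,
\[
\PP\Big(\sup_{J\times B(z,\sqrt\theta)}|Z_s[g]|>\lambda\theta^\kappa K,\ \ \sup_{r\in J}\|g(r)\|_{z,\theta}\le K\ \Big|\ \fF_s\Big)\le Ce^{-c\lambda^2}.
\]
\end{lemma}

\begin{proof}
Set $g$ equal to zero wherever $|g(r,y)|>Ke^{|y-z|/\sqrt\theta}$. This does not change the integral on the event in question. We may also take $K=1$. Brackets are controlled by the monotone seminorm $\|\phi\|_\Lambda^2=\iint|\phi(y)||\phi(y-y')|\,dy\,\Lambda(dy')$.

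Let $r\le\theta$ and $x\in B(z,\sqrt\theta)$. The functions $p_r$, $\sqrt r|\nabla p_r|$ and $r|\partial_rp_r|$, evaluated at $x-y$ and multiplied by $e^{|y-z|/\sqrt\theta}$, are at most $Cp_{2r}(x-y)$. Since $\int p_t\,d\Lambda$ is nonincreasing in $t$, {\bf (H1)} gives $\|p_{2r}\|_\Lambda^2\le Cr^{2\kappa-1}$. Put $\delta=|x-x'|+|t-t'|^{1/2}$. Then $Z_s[g](t,x)-Z_s[g](t',x')$ is the final value of a continuous martingale with bracket at most
\[
C\delta^{4\kappa}+C\int_0^\theta r^{2\kappa-1}\min(1,\delta^2/r)\,dr\le C\theta^{2\kappa}(\delta/\sqrt\theta)^{2\kappa}.
\]
So the increments are sub-Gaussian, conditionally on $\fF_s$. The field vanishes at $t=s$, and Dudley's chaining bound \cite[Chapter 2]{Tal} gives the claim.
\end{proof}

If $g$ also has compact support in $x$, we can take $\theta=1$ and $K=Ce^{-|z|}$. It follows that $Z_s[g]$ has continuous paths in the space of continuous functions vanishing at infinity.

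A \emph{cylinder of size} $\tau=2^{-j}$, $j\ge0$, is a set
\[
[t_0,t_0+\tau]\times B(x_0,3\ell),\qquad \ell=\tau^{1/3},\quad t_0\in\tfrac\tau2\ZZ,\quad x_0\in\tfrac{\ell}{\sqrt d}\ZZ^d .
\]
Its \emph{core} is $[t_0+\tau/2,t_0+\tau]\times B(x_0,\ell/2)$. The cores of any given size cover $\RR^{1+d}$. To a cylinder we attach $\sd(x)=(2\ell-|x-x_0|)_+$ and $\chi=\chi_0((\cdot-x_0)/\ell)$. Here $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $B(0,2)$ and supported in the interior of $B(0,3)$.

\begin{lemma}\label{lmild}
Let $U$ solve $\partial_tU=\Delta U+b+g\xi$ on a subset $[r,\rho]\times B(x_0,3\ell)$ of a cylinder, with $U,b,g$ bounded. Then for $r\le t\le\rho$ and $t-r\le\theta\le\tau$
\[
\chi U(t)=P_{t-r}(\chi U(r))+\int_r^tP_{t-r'}(\chi b(r'))\,dr'+Z_r[\chi g](t)+\mathcal R,
\]
where $|\mathcal R(x)|\le Ce^{-\sd(x)/\sqrt\theta}\sup|U|$ for all $x\in\RR^d$.
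\end{lemma}

\begin{proof}
The field $\chi U-Z_r[\chi g]$ is bounded. It solves the heat equation on $\RR^d$ with source $\chi b+U\Delta\chi-2\operatorname{div}(U\nabla\chi)$, and we apply Duhamel's formula. The last two terms are supported at distance at least $\sd(x)$ from $x$. Their contribution is at most $Ce^{-\sd(x)/\sqrt\theta}\sup|U|\int_0^\theta(\ell^{-2}+\ell^{-1}t^{-1/2})\,dt$, and $\theta\le\ell^2$.
\end{proof}

The last lemma turns short time estimates into moment bounds. A dyadic interval is an interval $[i2^{-j},(i+1)2^{-j}]$ with $j\ge0$.

\begin{lemma}\label{lcount}
Let $T\ge1$ and $L\ge0$ be integers. For each dyadic interval $J=[s,s+\theta]\subset[0,T]$ let $B_J\in\fF_{s+\theta}$ satisfy $\PP(B_J\,|\,\fF_{s-L\theta})\le\pi(\theta)$. Then $\nN=\sum_J1_{B_J}$ has all exponential moments, with bounds that depend only on $T,L,\pi$. Almost surely, $[0,T]$ is the union of at most $\nN+T$ nonoverlapping dyadic intervals $J$ for which $B_J$ does not occur.
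\end{lemma}

\begin{proof}
Let $\nN_{j,l}$ be the part of the sum with $\theta=2^{-j}$ and $s/\theta\equiv l$ modulo $L+1$. Successive conditioning gives $\log\EE e^{\lambda\nN_{j,l}}\le T2^je^\lambda\pi(2^{-j})$. By H\"older's inequality with the exponents $p_j=2(L+1)(j+1)^2$,
\[
\log\EE e^{\lambda\nN}\le(L+1)T\sum_j2^je^{\lambda p_j}\pi(2^{-j})<\infty.
\]
For the last assertion, start from the unit intervals and keep bisecting those for which $B_J$ occurs.
\end{proof}

\section{Uniform estimates of stochastic integrals}

In this section we work in one cylinder of size $\tau$, with fixed constants $M,N\ge1$. Nothing is assumed about the fields outside the cylinder.

\begin{definition}\label{dfam}
Let $I$ be a finite set, let $s_i\in[t_0,t_0+\tau]$, $i\in I$, be dyadic rationals, and let $\rho\le t_0+\tau$ be a stopping time. Suppose that $U_i$ solves $\partial_tU_i=\Delta U_i+b_i+g_i\xi$ on $[s_i,\rho]\times B(x_0,3\ell)$. We call $(U_i)_{i\in I}$ a \emph{Lipschitz family} if, at all points where the fields are defined,
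\begin{gather*}
|U_i|+|b_i|+|g_i|\le\tau^{-N},\\
|b_i-b_j|\le M\tau^{-1}|U_i-U_j|,\qquad |g_i-g_j|\le M\tau^{-\mu}|U_i-U_j|.
\end{gather*}
\end{definition}

Here and below, hypotheses and assertions about the $i$th member refer to the event $\{s_i<\rho\}$ and to the times $s_i\le t\le\rho$. We set $b_i$ and $g_i$ equal to zero outside $(s_i,\rho]$. The fields take values in a fixed Euclidean space, and $\Pi$ is a coordinate projection of that space.

\begin{theorem}\label{tkey}
There is $\tau_0>0$, independent of $I$, with the following property. Let $\tau\le\tau_0$, and let $(U_i)$ be a Lipschitz family with $|\Pi g_i|\le M\tau^{-\mu}$. Then, outside an event whose conditional probability given $\fF_{\min s_i}$ is at most $\exp(-\tau^{-\eta})$, we have for all $i$, all $t$ and all $x\in B(x_0,\ell)$
\begin{gather}
|\Pi Z_{s_i}[\chi g_i](t,x)|\le\tau^\eta,\label{key1}\\
|\Pi U_i(t,x)-P_{t-s_i}(\chi\Pi U_i(s_i))(x)|\le\tau\sup|\Pi b_i|+2\tau^\eta.\label{key2}
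\end{gather}
\end{theorem}

\begin{proof}
By Lemma \ref{lmild}, \eqref{key2} follows from \eqref{key1}. Put
\[
\beta=\eta/(d+4),\qquad k=\lceil(N+3)/\beta\rceil,
\]
and let $n>\max(8,k)$ be a power of two, to be fixed in Step 5. In this proof $C$ does not depend on $n$, $\tau$ or $I$. We choose $\tau_0$ last. So we may freely use inequalities that hold for small $\theta$ once $n$ is fixed.

The \emph{scales} are the numbers $\theta=\tau n^{-j}\le\tau^{1+\eta}$. They satisfy $\theta/\tau\le\theta^{\eta/2}$. Dividing $[t_0,t_0+\tau]$ into intervals of length $\theta$ gives the \emph{blocks} of scale $\theta$. For a block $J=[s,s+\theta]$ we write
\[
\theta'=\theta/n,\quad r_l=s+l\theta',\quad I_J=\{i:s_i\le s\},\quad B_\theta=\{x:\sd(x)\ge\theta^{1/3}\}.
\]
Define $V_{ij}=\chi(U_i-U_j)$ and
\[
D_{ij}(r,t)=V_{ij}(t)-P_{t-r}V_{ij}(r),\qquad Z_i(r,t)=\Pi Z_r[\chi g_i](t).
\]
Both $F=D_{ij}$ and $F=Z_i$ satisfy
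\begin{equation}\label{add}
F(r,t)=P_{t-r'}F(r,r')+F(r',t)\quad(r\le r'\le t),\qquad |F(r,t)|\le C\tau^{-N}\ \text{ on }\RR^d.
\end{equation}
For $Z_i$ the bound comes from Lemma \ref{lmild}. That lemma also gives, for $t-r\le\theta$,
\begin{multline}\label{DZ}
|D_{ij}(r,t)(y)-Z_r[\chi(g_i-g_j)](t,y)|\\
\le C\theta^{\eta/2}\sup_{r\le r'\le t}\|V_{ij}(r')\|_{y,\theta}+C\theta^{-N}e^{-\sd(y)/\sqrt\theta}.
\end{multline}
If $y\in B_\theta$, the last term is at most $\theta^3$.

\smallskip
\emph{Step 1: the exceptional event.}
Let $G_\theta$ be a maximal $\sqrt\theta$--separated subset of $B_\theta$. Take a block $J$ with $I_J\ne\emptyset$, a time $r\in\{s,r_k\}$ and a point $z\in G_\theta$. Among the subsets of $I_J$ with $\min(|I_J|,\lfloor\exp(\theta^{-\eta})\rfloor)$ elements, let $\mM(J,r,z)$ be the first one, in a fixed order, that minimizes
\[
\max_{i\in I_J}\ \min_{j\in\mM}\ \|V_{ij}(r)\|_{z,\theta}.
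\]
If $\rho\le r$, take the first subset. We call $\mM(J,r,z)$ a \emph{net}. It is $\fF_r$--measurable.

For $i,j$ in this net let $S(y)=\sup_{r\le t\le(s+\theta)\wedge\rho}\|V_{ij}(t)\|_{y,\theta}$. We require, for $t\in[r,s+\theta]$ and $y\in B(x_0,3\ell)$,
\begin{equation}\label{good}
|Z_i(r,t)(y)|\le\theta^{4\eta},\qquad |Z_r[\chi(g_i-g_j)](t,y)|\le\theta^{4\eta}S(y)+\theta^3.
\end{equation}
To estimate the probability of this, cover $B(x_0,3\ell)$ by at most $\theta^{-d}$ balls of radius $\sqrt\theta$. On each of them apply Lemma \ref{lgauss}, conditionally on $\fF_r$, with $\lambda=\theta^{-\eta}$. For the first bound take $K=M\theta^{-\mu}$. For the second use all powers of two $K\in[\theta^3,4\theta^{-N}]$, together with the Lipschitz condition on $g$. Since $\lambda\theta^{\kappa-\mu}=\theta^{5\eta}$, this gives \eqref{good}.

A net contains at most $\exp(2\theta^{-\eta})$ pairs, and the number of all other choices at scale $\theta$ is at most $\theta^{-C}$. Thus \eqref{good} holds for all nets, outside an event of conditional probability at most
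\[
\sum_\theta\theta^{-C}\exp(2\theta^{-\eta}-c\theta^{-2\eta})\le\exp(-\tau^{-\eta}).
\]
We work outside this event. The rest of the proof is deterministic.

\smallskip
\emph{Step 2: pairs in a net.}
Let $i,j\in\mM(J,r,z)$. By \eqref{DZ} and \eqref{good}, for $y\in B(x_0,3\ell)$
\begin{equation}\label{pair0}
|D_{ij}(r,t)(y)|\le C\theta^{\eta/2}S(y)+\theta^3+C\theta^{-N}e^{-\sd(y)/\sqrt\theta}.
\end{equation}
Hence $|V_{ij}(t,y)|$ is at most $C\|V_{ij}(r)\|_{y,\theta}$ plus the right side of \eqref{pair0}. This is true for all $y$, because $V_{ij}$ vanishes outside the ball. Multiply by $e^{-|x-y|/\sqrt\theta}$ with $x\in B_\theta$, and take the supremum over $y$ and $t$. By \eqref{norms}, and since $\sd$ is $1$--Lipschitz,
\[
S(x)\le C\|V_{ij}(r)\|_{x,\theta}+\tfrac12S(x)+2\theta^3 .
\]
We insert this in \eqref{pair0} and use $2\beta<\eta/2$. The result is
\begin{equation}\label{pair}
|D_{ij}(r,t)(x)|\le\theta^{2\beta}\|V_{ij}(r)\|_{x,\theta}+3\theta^3,\qquad x\in B_\theta,\ t\in[r,s+\theta].
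\end{equation}

\smallskip
\emph{Step 3: the induction.}
We claim that for every block $J=[s,s+\theta]$, every $t\in J$ and every $x\in B_\theta$:
\begin{itemize}
\item[(a)] $|D_{ij}(s,t)(x)|\le\theta^\beta\|V_{ij}(s)\|_{x,\theta}+\theta^2$ for $i,j\in I_J$;
\item[(b)] $|Z_i(s,t)(x)|\le\theta^{3\eta}$ for $i\in I_J$;
\item[(c)] $|Z_i(s_i,t)(x)|\le n\theta^{3\eta}$ if $s<s_i\le t$.
\end{itemize}
At all sufficiently small scales, each net equals $I_J$ and each $s_i$ is an endpoint of a block. There the claim follows from \eqref{good} and \eqref{pair} with $r=s$. This is the only use of the finiteness of $I$.

Now assume the claim at scale $\theta'$, and fix $J$ of scale $\theta$. We abbreviate $\|\cdot\|_x=\|\cdot\|_{x,\theta}$. Let $x\in B_\theta$. Its distance from the complement of $B_{\theta'}$ is at least $\theta^{1/3}/2$. So for the fields $F$ in \eqref{add}, the points outside $B_{\theta'}$ contribute at most $\theta^3$ to $\|F\|_x$. The induction hypothesis therefore gives, for $r_l\le t\le r_{l+1}$,
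\begin{equation}\label{fine}
\|D_{ij}(r_l,t)\|_x\le\theta'^\beta\|V_{ij}(r_l)\|_x+\theta'^2,\qquad \|Z_i(r_l,t)\|_x\le\theta'^{3\eta},
\end{equation}
provided $s_i,s_j\le r_l$. It also gives $\|Z_i(s_i,t)\|_x\le n\theta'^{3\eta}$ if $r_l<s_i\le t\le r_{l+1}$.

Let $i,j\in I_J$ and $r_l\le t\le r_{l+\nu}$, where $1\le\nu\le n-l$. By \eqref{add}, \eqref{norms} and \eqref{fine},
\[
\|D_{ij}(r_l,t)\|_x\le C\nu\Big(\theta'^\beta\max_{r_l\le r_{l'}\le t}\|V_{ij}(r_{l'})\|_x+\theta'^2\Big).
\]
Since $Cn\theta'^\beta\le1/2$, the maximum can be absorbed. We obtain
\begin{equation}\label{stab}
\begin{aligned}
\|V_{ij}(t)\|_x&\le C\big(\|V_{ij}(r_l)\|_x+n\theta'^2\big),\\
\|D_{ij}(r_l,t)\|_x&\le C\nu\big(\theta'^\beta\|V_{ij}(r_l)\|_x+\theta'^2\big).
\end{aligned}
\end{equation}

\smallskip
\emph{Step 4: the nets at time $r_k$ are accurate.}
Suppose that $r_k<\rho$, and fix $z\in G_\theta$. Consider a class of indices in $I_J$ such that $\|V_{ij}(r_l)\|_z\le\eps_l$ for all $i,j$ in the class, and fix one member $j$. By \eqref{norms}, the functions
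\[
y\mapsto e^{-|y-z|/\sqrt\theta}P_{\theta'}V_{ij}(r_l)(y)
\]
are bounded by $C\eps_l$ and have Lipschitz constant at most $C\eps_l/\sqrt{\theta'}$. Outside $B(z,\sqrt\theta\log^2\theta)$ they are at most $2\theta^{-N}e^{-\log^2\theta}\le\theta'^2$. Inside this ball take a grid of mesh $\theta^\beta\sqrt{\theta'}$, and round their values on the grid to multiples of $\theta^\beta\eps_l$. This splits the class into subclasses, and the logarithm of their number is at most
\[
C\big(\sqrt n\,\theta^{-\beta}\log^2\theta\big)^d\log(1/\theta)\le\theta^{-(d+1)\beta}.
\]
For $i,i'$ in the same subclass, $\|P_{\theta'}V_{ii'}(r_l)\|_z\le C\theta^\beta\eps_l+2\theta'^2$. Together with \eqref{fine} this gives
\[
\|V_{ii'}(r_{l+1})\|_z\le\eps_{l+1}:=C\theta^\beta\eps_l+C\theta'^2.
\]
Start with the single class $I_J$ and $\eps_0=2\theta^{-N}$. After $k$ steps we have $\eps_k\le3C\theta'^2$, because $k\beta\ge N+3$. The number of classes is then at most $\exp(k\theta^{-(d+1)\beta})\le\exp(\theta^{-\eta})$. Choose one index from each class. The net does at least as well as this choice. So each $i\in I_J$ has a partner $\bar\imath\in\mM(J,r_k,z)$ with
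\[
\|V_{i\bar\imath}(r_k)\|_z\le C\theta'^2.
\]

\smallskip
\emph{Step 5: closing the induction.}
Let $x\in B_\theta$, and choose $z\in G_\theta$ with $|x-z|\le\sqrt\theta$. Let $i,j\in I_J$, with partners $\bar\imath,\bar\jmath$, and let $t>r_k$. By Step 4 and \eqref{stab},
\begin{equation}\label{close}
\|V_{i\bar\imath}(t)\|_x+\|D_{i\bar\imath}(r_k,t)\|_x\le Cn\theta'^2=C\theta^2/n ,
\end{equation}
and the same holds for $j$. Write
\[
D_{ij}(s,t)=P_{t-r_k}D_{ij}(s,r_k)+D_{\bar\imath\bar\jmath}(r_k,t)+D_{i\bar\imath}(r_k,t)-D_{j\bar\jmath}(r_k,t).
\]
We estimate the first term by \eqref{stab} with $\nu=k$, and the last two by \eqref{close}. For the second we use \eqref{pair} and $\|V_{\bar\imath\bar\jmath}(r_k)\|_x\le C(\|V_{ij}(s)\|_x+n\theta'^2)$. This gives
\[
|D_{ij}(s,t)(x)|\le\big(Ckn^{-\beta}+C\theta^\beta\big)\theta^\beta\|V_{ij}(s)\|_x+(C/n+3\theta)\theta^2 .
\]
In the same way,
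\[
Z_i(s,t)=P_{t-r_k}Z_i(s,r_k)+Z_{\bar\imath}(r_k,t)+\Pi Z_{r_k}[\chi(g_i-g_{\bar\imath})](t).
\]
At $x$, the first term is at most $Ck\theta'^{3\eta}$ by \eqref{add} and \eqref{fine}. The second is at most $\theta^{4\eta}$ by \eqref{good}. The third is at most $C\theta^2$ by \eqref{DZ} and \eqref{close}. Hence
\[
|Z_i(s,t)(x)|\le\big(Ckn^{-3\eta}+C\theta^\eta\big)\theta^{3\eta}.
\]
If $t\le r_k$, both estimates follow directly from \eqref{stab} and \eqref{fine}. Finally, for $s<s_i\le t$ we sum over the blocks of scale $\theta'$ and get $|Z_i(s_i,t)(x)|\le Cn\theta'^{3\eta}$.

Neither $k$ nor $C$ depends on $n$. So we can fix $n$ with $Ckn^{-\beta}\le1/2$ for the constants $C$ in these three estimates. Then (a), (b) and (c) hold at scale $\theta$.

\smallskip
\emph{Step 6: conclusion.}
At the largest scale $\theta$ there are at most $n\tau^{-\eta}$ blocks, and $B_\theta\supset B(x_0,3\ell/2)$. Let $x\in B(x_0,\ell)$. Use \eqref{add} to split $Z_i(s_i,t)$ along these blocks. By (b), (c) and the bound in \eqref{add}, each piece has $\|\cdot\|_{x,\tau}$--norm at most $n\tau^{3\eta}$. Thus $|Z_i(s_i,t)(x)|\le Cn^2\tau^{2\eta}\le\tau^\eta$.
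\end{proof}

\section{Bounds for families of solutions}

Fix an integer $T\ge1$. All times in this section lie in $[0,T]$. Unless stated otherwise, $I$ is finite. The starting times $s_i$ are dyadic rationals, and $\rho_0$ is a stopping time. Constants may depend on $T$, but not on the family or on the point $z$.

To restrict a family to a cylinder, we replace $s_i$ by $s_i\vee t_0$, stop at $t_0+\tau$ at the latest, and discard the members that start later. We apply Theorem \ref{tkey} to at most $C\tau^{-C}$ cylinders of each size $\tau\le8r$, for some $r$. The total failure probability is then at most $\pi(r)$. Since the constants in $\pi$ can be enlarged, we may always assume that $r$ is small.

We begin with a local form of coming down from infinity.

\begin{lemma}\label{ldown}
Let $q>1$. There is a constant $A$ with the following property. Let $\zeta:\RR^d\to[0,1]$ be measurable, and let $u_i$ solve \eqref{spde}, with $\zeta\sigma$ in place of $\sigma$, on $[s_i,\rho_0]\times B(z,2)$. Let $0<r_0\le r\le1$ and $\delta(t)=\min(r,t+r_0)$, and assume that $|u_i(s_i)|\le\delta(s_i)^{-a}$ on $B(z,2)$. Then, outside an event of probability at most $\pi(r)$,
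\[
|u_i(t,x)|\le A\delta(t)^{-a}\qquad\text{for all $i$, all $t$ and all $x\in B(z,1)$}.
\]
If $\zeta=0$ on $B(z,2)$, the bound holds almost surely.
\end{lemma}

\begin{proof}
Put $\delta(t,x)=\min(\delta(t),(2-|x-z|)^3)$ for $x\in B(z,2)$, and let $A>1$. Let $\rho$ be the minimum of $\rho_0$ and the first time at which $\delta(t,x)^a|u_i(t,x)|=A$ for some $i$ and $x$.

Consider the cylinders of size $\tau\le r$ that lie over $B(z,2)$ and satisfy $\delta(t,x)\ge\tau$ at all their points with $t\ge0$. On such a cylinder $|u_i|\le K:=A\tau^{-a}$ up to time $\rho$. Since $K^{q-1}=A^{q-1}/\tau$, {\bf (H2)} shows that $U_i=u_i/K$ is a Lipschitz family with $|g_i|\le M\tau^{-\mu}$, where $M$ depends on $A$. For small $r$ we have $A\tau^\eta\le1$. By \eqref{key1}, outside an event of probability $\pi(r)$ we get on all these cylinders
\begin{equation}\label{Zsmall}
|Z_{s_i\vee t_0}[\chi\zeta\sigma(u_i)]|\le\tau^{-a}\qquad\text{on }B(x_0,\ell),\text{ up to time }\rho.
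\end{equation}
If $\zeta=0$ on $B(z,2)$, this is trivial for every $r$.

Assume \eqref{Zsmall}, and suppose that $|u_i(\rho,x)|=A\delta^{-a}$, where $\delta=\delta(\rho,x)$. Take a cylinder of size $\tau\in(2^{-13}\delta,2^{-12}\delta]$ whose core contains $(\rho,x)$. Since $4\ell\le\delta^{1/3}/4$, it is one of the cylinders above. Let $Z$ be the convolution in \eqref{Zsmall} and $Y=u_i-Z$. Then $\partial_tY=\Delta Y+f(Y+Z)$ holds pathwise in $(s_i\vee t_0,\rho)\times B(x_0,\ell)$. By {\bf (H2)} and {\bf (H3)} there are $C_0,c_1>0$, independent of $A$, such that
\[
f(Y+Z)\cdot Y\le-c_1|Y|^{q+1}\qquad\text{wherever }|Y|\ge C_0\tau^{-a}.
\]
By Kato's inequality, $|Y|$ is there a weak subsolution of $\partial_t\Psi=\Delta\Psi-c_1\Psi^q$. For a large $C_1\ge\max(1,C_0)$, the function
\[
\Psi(t,y)=C_1\Big(\tau^{-a}+(t-t_0)^{-a}+\Big(\frac{\ell}{\ell^2-|y-x_0|^2}\Big)^{2a}\Big)
\]
is a supersolution. It is infinite at $t=t_0$ and on the lateral boundary. If $s_i>t_0$, it dominates $|Y(s_i)|=|u_i(s_i)|\le\tau^{-a}$. The maximum principle gives $|Y|\le\Psi$. Hence $|u_i(\rho,x)|\le C\tau^{-a}\le C_2\delta^{-a}$, with $C_2$ independent of $A$. For $A>C_2$ this is a contradiction. It remains to note that $\delta(t,x)=\delta(t)$ on $B(z,1)$.
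\end{proof}

The next lemma controls growth over a short time, in the whole space at once. For $z\in\RR^d$ and $\theta\le1$ put
\[
w_t(x)=e^{(1+t)|x-z|},\qquad [v]_t=\sup_x\frac{|v(x)|}{w_t(x)},\qquad \theta_x=\min(\theta,|x-z|^{-1}).
\]
Far from $z$ the noise can only be controlled during the shorter time $\theta_x$. The weight grows by a fixed factor during that time.

\begin{lemma}\label{lstep}
There is $c_0\in(0,1]$ with the following property. Let $J=[s,s+\theta]$ be a dyadic interval, $s_i\in J$ and $\rho_0\le s+\theta$. Consider either of the following situations.
\begin{itemize}
\item[(i)] $q=1$, the $u_i$ are solutions on $[s_i,\rho_0]$, and $v_i=u_i/K$, where $K\ge1$ is $\fF_s$--measurable.
\item[(ii)] $u_i,u_i'$ are solutions on $[s_i,\rho_0]$ with $\la u_i(t,x)\ra,\la u_i'(t,x)\ra\le c_0\theta_x^{-a}$, and $v_i=(u_i-u_i')/K_i$, where $K_i>0$ is $\fF_{s_i}$--measurable.
\end{itemize}
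If $[v_i(s_i)]_{s_i}\le1$ for all $i$, then
\[
\PP\big([v_i(t)]_t\ge4\text{ for some }i,t\ \big|\ \fF_s\big)\le\pi(\theta).
\]
In {\rm (ii)} it suffices that $u_i,u_i'$ are continuous adapted $E$--valued processes which solve \eqref{spde} in $B(z,R)$, provided that $|v_i(t)|\le w_t$ outside $B(z,R-1)$.
\end{lemma}

\begin{proof}
Let $\rho$ be the minimum of $\rho_0$ and the first time at which some $[v_i(t)]_t$ equals $4$. The supremum in $[v_i(t)]_t$ is attained, because $v_i(t)\in E$.

Consider the cylinders whose core contains a point $(t,x)$ with $t\in J$ and $4\theta_x\le\tau<8\theta_x$. In the last variant we also require $x\in B(z,R-1)$. Such a point has $|x-z|<8/\tau$, so there are at most $C\tau^{-C}$ of these cylinders of size $\tau\le8\theta$. On each of them $\theta_y\ge\tau/16$, and $w_t(y)$ is comparable to $w_*=w_{t_0}(x_0)\ge1$.

In case (i), $U_i=v_i/w_*$ is a Lipschitz family up to time $\rho$, with bounded $b_i$ and $g_i$. Here we take $\Pi=\mathrm{id}$.

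In case (ii), $v_i$ solves
\[
\partial_tv_i=\Delta v_i+F(u_i,u_i')v_i+\Sigma(u_i,u_i')v_i\,\xi ,
\]
where $F(u,u')$ and $\Sigma(u,u')$ are the averages of $Df$ and $D\sigma$ over the segment from $u'$ to $u$. On the ball $\la u\ra,\la u'\ra\le c_0(16/\tau)^a$, {\bf (H2)} gives
\[
|F|\le Cc_0^{q-1}/\tau\ \text{ if }q>1,\qquad |F|\le C\ \text{ if }q=1,\qquad |\Sigma|\le C\tau^{-\mu}.
\]
On this ball the Lipschitz constants of $F$ and $\Sigma$ are at most $\tau^{-N_0}$, for a fixed $N_0$. Consequently
\begin{equation}\label{triple}
U_i=\big(\tau^{-N_0}u_i,\ \tau^{-N_0}u_i',\ v_i/w_*\big)
\end{equation}
is a Lipschitz family up to time $\rho$. With $\Pi$ the projection onto the third entry, it satisfies $|\Pi g_i|\le M\tau^{-\mu}$.

In both cases \eqref{key2} holds on all these cylinders, outside an event of conditional probability $\pi(\theta)$. Assume that it holds, and suppose that $|v_i(\rho,x)|=4w_\rho(x)$. Take a cylinder of size $\tau\in[4\theta_x,8\theta_x)$ whose core contains $(\rho,x)$, and put $r=s_i\vee t_0$. For small $\theta$ we have $w_t(y)\le2w_t(x)$ on the cylinder. We claim that
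\[
|v_i(r,y)|\le2w_\rho(x)\qquad\text{for }y\in B(x_0,3\ell).
\]
If $r=s_i$, this follows from the initial bound. Otherwise $\theta\ge\rho-r\ge\tau/2\ge2\theta_x$. This forces $\theta_x=|x-z|^{-1}$, so that $w_r(x)\le e^{-2}w_\rho(x)$. Then $|v_i(r,y)|\le8w_r(x)\le2w_\rho(x)$, as claimed.

For small $c_0$ and $\theta$, the drift term in \eqref{key2}, multiplied by $w_*$, is at most $w_\rho(x)$. We arrive at $|v_i(\rho,x)|\le(3+C\tau^\eta)w_\rho(x)<4w_\rho(x)$, a contradiction.
\end{proof}

\begin{proposition}\label{pgrowth}
Let $u_i$ be solutions on $[s_i,T]$ with deterministic initial values. For all $\eps>0$ and $p<\infty$,
\[
\Big\|\max_i\sup_{s_i\le t\le T}|u_i(t)|_{2\eps}\Big\|_{L^p(\Omega)}\le C_{\eps,p}\Big(1+\max_i|u_i(s_i)|_\eps\Big).
\]
If $q>1$, the same bound holds with $\zeta\sigma$ in place of $\sigma$, uniformly in $\zeta$.
\end{proposition}

\begin{proof}
Let $K_z=C\la z\ra^\eps(1+\max_i|u_i(s_i)|_\eps)$, with $C$ so large that $K_z\ge1$ and $|u_i(s_i,x)|\le K_ze^{|x-z|-2}$. Let $\Theta_z$ be the supremum of $|u_i(t,x)|$ over all $i$, $t$ and $x\in B(z,1)$.

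If $q>1$, Lemma \ref{ldown} with $r_0=r=(\lambda K_z)^{-1/a}$ gives $\PP(\Theta_z>A\lambda K_z)\le\pi(\lambda^{-1/a})$ for $\lambda\ge1$. If $q=1$, put
\[
K(t)=K_z\vee\max_{i:\,s_i\le t}[u_i(t)]_t,\qquad B_J=\Big\{\sup_JK>4K(s)\Big\}\quad\text{for }J=[s,s+\theta].
\]
By Lemma \ref{lstep}(i), Lemma \ref{lcount} applies with $L=0$. It gives $\Theta_z\le C4^{\nN}K_z$.

In both cases $\EE\Theta_z^p\le CK_z^p$ for all $p$. Multiply by $\la z\ra^{-2\eps p}$ with $\eps p>d$, and sum over $z\in d^{-1/2}\ZZ^d$.
\end{proof}

From now on the weight $w_t$ is centered at $z=0$.

\begin{proposition}\label{pstab}
Let $I$ be countable, and let $u_i,u_i'$ be solutions on $[s_i,T]$. Let $K_i\ge[u_i(s_i)-u_i'(s_i)]_{s_i}$ be $\fF_{s_i}$--measurable, and put $\Theta=\sup_{i,t}\max(|u_i(t)|_{a/2},|u_i'(t)|_{a/2})$. Then for $\theta=2^{-j}$
\[
\PP\Big(\Theta<\theta^{-a/4},\ \ [u_i(t)-u_i'(t)]_t>4^{T/\theta}K_i\text{ for some }i,t\Big)\le\pi(\theta).
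\]
It suffices that $u_i,u_i'$ are continuous adapted $E$--valued processes which solve \eqref{spde} in $B(0,R)$, provided that
\[
K_i\ge2\theta^{-a/4}\sup_{|x|\ge R-1}\la x\ra^{a/2}e^{-|x|}.
\]
\end{proposition}

\begin{proof}
By monotone limits we may assume that $I$ is finite and $K_i>0$. Stop when one of the norms in $\Theta$ reaches $\theta^{-a/4}$. We have $\theta_x^{-a}\ge\theta^{-a/2}(\la x\ra/2)^{a/2}$. So for small $\theta$ the size condition of Lemma \ref{lstep}(ii) holds up to the stopping time. Apply that lemma on each of the $T/\theta$ dyadic intervals $[s,s+\theta]$, with the starting times $r_i=s\vee s_i$ and the constants $K_i\vee[u_i(r_i)-u_i'(r_i)]_{r_i}$.
\end{proof}

\section{Global solutions and the stochastic flow}

\begin{lemma}\label{lexist}
For every starting time $s$ and every $h\in E$, \eqref{spde} has at most one solution with $u(s)=h$. If $h\in\dD$, a global solution exists, and $u(t)$ is $\fF_{s,t}$--measurable.
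\end{lemma}

\begin{proof}
By stationarity we may take $s=0$. Uniqueness follows from Proposition \ref{pstab} with $K_i=0$, letting $\theta\to0$.

For $q=1$ the classical Picard iteration \cite{Wal,Dal}, which applies without change to systems, gives a mild solution. Its moments of all orders are bounded on $[0,T]\times\RR^d$. Kolmogorov's criterion then gives a continuous version with $\sup_z\EE\sup_{[0,T]\times B(z,1)}|u|^p<\infty$ for all $p$. Its paths are bounded, and hence continuous, in $E$.

Let $q>1$ and $\zeta=1_{B(0,R)}$. Compose $f$ and $\sigma$ with the radial projection onto $B(0,n)$, and solve the equation with noise coefficient $\zeta\sigma$ by Picard iteration. By the remark after Lemma \ref{lgauss}, the solution is continuous in the supremum norm. These solutions agree until that norm reaches $n$. Apply Lemma \ref{ldown}, with $r_0=r$ and $Ar^{-a}=n/2$, on unit balls covering $\RR^d$. Only finitely many of the balls carry an exceptional event. So the probability of reaching $n$ before time $T$ tends to zero as $n\to\infty$. We obtain a global solution $u^R$ of the equation with noise coefficient $\zeta\sigma$.

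For $R'\ge R$, both $u^R$ and $u^{R'}$ solve \eqref{spde} in $B(0,R)$. By Proposition \ref{pgrowth}, the corresponding $\Theta$ is bounded in probability, uniformly in $R,R'$. Use the last part of Proposition \ref{pstab}, letting first $R\to\infty$ and then $\theta\to0$. It shows that $u^R$ is Cauchy in probability, locally uniformly in space and time. By Proposition \ref{pgrowth} it is Cauchy in probability in $C([0,T];E)$. The limit solves \eqref{spde}, since locally uniform convergence in probability is enough to pass to the limit in the weak formulation. Each step preserves $\fF_{0,t}$--measurability.
\end{proof}

A \emph{continuous flow} is a continuous map $(s,t,h)\mapsto\Phi_{s,t}h$ from $\{s\le t\}\times E$ to $E$ such that $\Phi_{s,s}=\mathrm{id}$ and $\Phi_{r,t}\Phi_{s,r}=\Phi_{s,t}$ for $s\le r\le t$.

\begin{theorem}\label{tflow}
Assume {\bf (H1)}--{\bf (H3)}. There is a random continuous flow $\Phi(\omega)$ such that, for every $s\in\RR$ and $h\in E$, the process $t\mapsto\Phi_{s,t}h$ is the unique solution of \eqref{spde} with value $h$ at time $s$. The variable $\Phi_{s,t}h$ is $\fF_{s,t}$--measurable.
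\end{theorem}

\begin{proof}
For dyadic $s$ and $h\in\dD$ let $u^{s,h}$ be the solution from Lemma \ref{lexist}, extended by $u^{s,h}(t)=h$ for $t<s$. We apply Section 4 on $[-T,T]$, which is allowed by stationarity. Almost surely, the following three statements hold for all $T,K\in\NN$, with all times in $[-T,T]$.

\smallskip

(1) For every rational $\eps>0$, $|u^{s,h}(t)|_{2\eps}$ is bounded uniformly over $s$, $t$ and $|h|_\eps\le K$. This follows from Proposition \ref{pgrowth} by monotone convergence.

\smallskip

(2) There is $C(\omega)<\infty$ such that, for $|h|_{a/4},|h'|_{a/4}\le K$, dyadic $r\ge s\vee s'$ and $t\ge r$,
\begin{equation}\label{lip}
\sup_xe^{-(1+2T)|x|}|u^{s,h}-u^{s',h'}|(t,x)\le C(\omega)\sup_xe^{-|x|}|u^{s,h}-u^{s',h'}|(r,x).
\end{equation}
Indeed, apply Proposition \ref{pstab} to the family indexed by $(s,h,s',h',r)$, with starting time $r$ and with $K_i$ equal to the supremum on the right. By (1), $\Theta<\infty$ almost surely. Now let $\theta\to0$.

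\smallskip

(3) For each $h\in\dD$, $u^{s,h}(t)\to h$ in $E$ as $t-s\downarrow0$, uniformly in $s$. To see this, fix $R$ and $K'$. Take a finite set of starting times, and stop when one of the $|u^{s,h}|$ reaches $K'$ on $B(0,R+1)$. On small cylinders over $B(0,R+1)$ these solutions form a Lipschitz family with bounded coefficients. Every interval $[s,s+\tau/2]$ lies in the time interval of a cylinder of size $\tau$. So \eqref{key2} gives
\[
|u^{s,h}(t,x)-h(x)|\le o(1)\qquad\text{for }|x|\le R,\ 0\le t-s\le\tau/2,
\]
up to the stopping time and outside an event of probability $\pi(\tau)$. Here $o(1)$ is deterministic, tends to zero with $\tau$, and does not depend on the set of starting times. Let that set increase, then let $\tau\to0$, then $K'\to\infty$, and use (1).

\smallskip

Fix $\omega$ for which (1)--(3) hold. Let $(s_n,h_n)$, with $s_n$ dyadic and $h_n\in\dD$, converge in $\RR\times E$. We show that $u^{s_n,h_n}$ is Cauchy in $C([-T,T];E)$ for large $T$. By (1) it is enough to use the norm $\sup_{t,x}e^{-(1+2T)|x|}|\cdot|$. Given $\delta>0$, choose $l$ with $\sup_xe^{-|x|}|h_n-h_l|\le\delta$ for $n\ge l$. By (2), $u^{s_n,h_n}$ is within $C\delta$ of $u^{s_n,h_l}$. Now let $s_n\le s_{n'}$, with $n,n'$ large. Then $u^{s_n,h_l}-u^{s_{n'},h_l}$ is small up to time $s_{n'}$ by (3), and after that time by (2). This proves the Cauchy property.

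Hence $(s,h)\mapsto u^{s,h}$ extends continuously to $\RR\times E$, and we set $\Phi_{s,t}h=u^{s,h}(t)$. By continuity, \eqref{lip} extends to all real times and all $h,h'\in E$. The choice $s'=r$, $h'=\Phi_{s,r}h$ gives the flow property. For fixed $(s,h)$ we approximate with $s_n\downarrow s$ and pass to the limit in the weak formulation. This shows that $\Phi_{s,\cdot}h$ is the solution and has the stated measurability. Outside an $\fF$--measurable set of full measure we let $\Phi$ be the identity flow.
\end{proof}

\section{Random dynamical systems}

Write $\sT_yh=h(\cdot+y)$ and $\vartheta_t=\vartheta_{t,0}$.

\begin{definition}
A \emph{continuous random dynamical system} on $E$ is a measurable map $\varphi:\RR^+\times\Omega\times E\to E$ which is continuous in $(t,h)$ and satisfies, for all $s,t\ge0$, $\omega\in\Omega$ and $h\in E$,
\[
\varphi(0,\omega,h)=h,\qquad\varphi(t+s,\omega,h)=\varphi(t,\vartheta_s\omega,\varphi(s,\omega,h)).
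\]
It is \emph{translation covariant} if $\varphi(t,\vartheta_{0,y}\omega,\sT_yh)=\sT_y\varphi(t,\omega,h)$ for all $t,y,\omega,h$.
\end{definition}

\begin{theorem}\label{trds}
Assume {\bf (H1)}--{\bf (H3)}. There is a translation covariant continuous random dynamical system $\varphi$ on $E$ such that, for every $h\in E$, $\varphi(\cdot,\cdot,h)$ is the solution of \eqref{spde} with initial condition $h$.
\end{theorem}

\begin{proof}
We use the standard perfection argument for equivariant maps; see \cite[Appendix B]{Zim} and \cite{AS}. The group $\RR^{1+d}$ acts on continuous flows by
\[
(\gamma\cdot\Phi)_{s,t}=\sT_y\Phi_{s+r,t+r}\sT_{-y},\qquad\gamma=(r,y).
\]
Put $\Psi(\gamma,\omega)=(-\gamma)\cdot\Phi(\vartheta_\gamma\omega)$. Its evaluations at points $(s,t,h,x)$ are jointly measurable in $(\gamma,\omega)$, and countably many of them determine a continuous flow. For fixed $\gamma$, the trajectories of $\Psi(\gamma,\cdot)$ solve \eqref{spde}. So $\Psi(\gamma,\omega)=\Phi(\omega)$ almost surely, by uniqueness.

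Let $\Omega_*$ be the set of $\omega$ for which $\Psi(\cdot,\omega)$ is constant Lebesgue almost everywhere, and call the constant $\tilde\Phi(\omega)$. By Fubini's theorem, $\Omega_*$ and $\tilde\Phi$ are measurable, $\PP(\Omega_*)=1$, and $\tilde\Phi=\Phi$ almost surely. The identity
\[
\Psi(\gamma,\vartheta_{\gamma'}\omega)=\gamma'\cdot\Psi(\gamma+\gamma',\omega)
\]
shows that $\Omega_*$ is invariant and that
\begin{equation}\label{cov}
\tilde\Phi(\vartheta_\gamma\omega)=\gamma\cdot\tilde\Phi(\omega)\qquad\text{for all }\gamma
\end{equation}
on $\Omega_*$. Outside $\Omega_*$ let $\tilde\Phi$ be the identity flow, so that \eqref{cov} holds for every $\omega$.

Define $\varphi(t,\omega,h)=\tilde\Phi_{0,t}(\omega)h$. This map is measurable in $\omega$ and continuous in $(t,h)$, hence jointly measurable. The cocycle property and the covariance follow from \eqref{cov} and the flow property.
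\end{proof}

From now on $\Phi$ denotes the version $\tilde\Phi$.

\section{The random attractor}

In this section $q>1$. Apply Lemma \ref{ldown} to finite subsets of $\dD$, with $r_0$ small, and use the continuity of the flow. For all $s\in\RR$, $z\in\RR^d$ and $r\le1$ we get
\begin{equation}\label{down}
\PP\Big(\sup_{h\in E}\ \sup_{s+r\le t\le s+2}\ \sup_{B(z,1)}|\Phi_{s,t}h|>Ar^{-a}\Big)\le\pi(r).
\end{equation}
Summing over $z$, we see that
\begin{equation}\label{mom}
\sup_{h\in E}\ \sup_{0\le t\le1}|\Phi_{-1,t}h|_\eps\quad\text{has all moments, for every }\eps>0.
\end{equation}
The next result is the corresponding estimate for differences. Let $Q_z=z+[0,1]^d$.

\begin{proposition}\label{psmooth}
Let $\alpha=\eta/2$. There is an $\fF_{-1,1}$--measurable random variable $X\ge1$, with all moments, such that for all $h,h'\in\Phi_{-1,0}E$
\[
\sup_{0\le t\le1}\sup_{Q_0}|\Phi_{0,t}h-\Phi_{0,t}h'|+\|\Phi_{0,1}h-\Phi_{0,1}h'\|_{C^\alpha(Q_0)}\le X\sup_ye^{-|y|}|h(y)-h'(y)|.
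\]
\end{proposition}

\begin{proof}
Let $L$ be a large integer, and let $J=[s,s+\theta]\subset[0,1]$ be dyadic. If $L\theta>1$, put $B_J=\Omega$. Otherwise let $B_J$ be the event that
\[
[\Phi_{s,t}h-\Phi_{s,t}h']_t>4[h-h']_s\qquad\text{for some }t\in J\text{ and }h,h'\in\Phi_{s-L\theta,s}E.
\]
By continuity it is enough to consider $h,h'\in\Phi_{s-L\theta,s}\dD$. So $B_J\in\fF_{s-L\theta,s+\theta}$, and $B_J$ is independent of $\fF_{s-L\theta}$.

Apply \eqref{down} with starting time $s-L\theta$ and $r=L\theta_y$, on the balls $B(y,1)$, $y\in d^{-1/2}\ZZ^d$. We have $\sum_y\pi(L\theta_y)\le\pi(\theta)$. So outside an event of probability $\pi(\theta)$, all solutions started at time $s-L\theta$ satisfy
\[
\la u(t,x)\ra\le1+A(2/L)^a\theta_x^{-a}<c_0\theta_x^{-a}\qquad\text{on }J\times\RR^d ,
\]
provided $L$ is large. Now apply Lemma \ref{lstep}(ii) to finite families of pairs of such solutions, stopped when $\sup_x\theta_x^a\la u(t,x)\ra$ reaches $c_0$ for one of them. Use the constants $K_i=[h-h']_s+1/j$, $j\in\NN$. Passing to the limit gives $\PP(B_J)\le\pi(\theta)$. By Lemma \ref{lcount} and the flow property,
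\begin{equation}\label{lipmom}
[\Phi_{0,t}h-\Phi_{0,t}h']_t\le4^{\nN+1}[h-h']_0,\qquad 0\le t\le1,\quad h,h'\in\Phi_{-1,0}E,
\end{equation}
and $4^\nN$ has all moments.

It remains to bound the H\"older seminorm. Consider the countable family of triples $(u,u',v)$, where $u,u'$ start in $\dD$ at time $-1$ and
\[
v=\frac{u-u'}{[u(0)-u'(0)]_0+1/j},\qquad j\in\NN.
\]
Let $\Theta$ be the supremum of $|u|,|u'|,|v|$ over this family and over $[0,1]\times B(0,\sqrt d+4)$. By \eqref{mom} and \eqref{lipmom}, $\Theta$ has all moments.

Put $\eps=\min(a,\eta)/2$. Take a finite subfamily, and stop it when one of these fields reaches $\tau^{-\eps}$ on that ball. As in \eqref{triple}, $(\tau^{-N_0}u,\tau^{-N_0}u',\tau^\eps v)$ is a Lipschitz family, and now $|F|\le C\tau^{-1/2}$. Apply \eqref{key2} on the cylinders with $t_0=1-\tau$ whose cores meet $\{1\}\times Q_0$, and let the subfamily increase. Outside an event of probability $\pi(\tau)+\PP(\Theta\ge\tau^{-\eps})$, every $v$ satisfies
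\[
|v(1)-P_\tau(\chi v(1-\tau))|\le C\tau^{\eta-\eps}\qquad\text{on each of the balls }B(x_0,\ell).
\]
Also $|\nabla P_\tau(\chi v(1-\tau))|\le C\tau^{-1/2-\eps}$. Therefore
\[
|v(1,x)-v(1,y)|\le C\tau^\alpha\qquad\text{for }x,y\in Q_0,\ |x-y|\le\tau.
\]
This fails with probability $O(\tau^p)$ for every $p$. Let $\tau_*\le1$ be the largest power of two such that it holds for all sizes $\tau\le\tau_*$. Then $1/\tau_*$ has all moments, and the $C^\alpha$ seminorm of $v(1)$ is at most $C+2\Theta\tau_*^{-\alpha}$. Let $j\to\infty$ and use the density of $\dD$. The smallest admissible $X\ge1$ is a countable supremum of $\fF_{-1,1}$--measurable variables.
\end{proof}

For a random variable $Y$ we write $Y_{l,z}=Y\circ\vartheta_{l,z}$. By \eqref{cov}, Proposition \ref{psmooth} holds on $[l,l+1]\times Q_z$ for $h,h'\in\Phi_{l-1,l}E$, with the constant $X_{l,z}$ and the weight $e^{-|y-z|}$.

\begin{theorem}\label{tatt}
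Assume {\bf (H1)}--{\bf (H3)} with $q>1$.

{\rm (i)} On a shift invariant set of full measure there is a nonempty random compact set $\aA(\omega)\subset E$ such that, for all $t\ge0$ and $y\in\RR^d$,
\[
\varphi(t,\omega,\aA(\omega))=\aA(\vartheta_t\omega),\qquad\aA(\vartheta_{0,y}\omega)=\sT_y\aA(\omega),
\]
and
\[
\lim_{t\to\infty}\ \sup_{h\in E}\ \operatorname{dist}\big(\varphi(t,\vartheta_{-t}\omega,h),\aA(\omega)\big)=0 .
\]

{\rm (ii)} There are a constant $\lambda$ and an integrable random variable $Y$ such that, almost surely, for all $h,h'\in\aA(\omega)$, $t\ge0$ and $z\in\ZZ^d$,
\[
\sup_{Q_z}|\varphi(t,\omega,h)-\varphi(t,\omega,h')|\le Y_{0,z}\,e^{\lambda t}\sup_ye^{-|y-z|/2}|h(y)-h'(y)|.
\]
\end{theorem}

Part (ii) says that a perturbation at distance $R$ is not felt, up to an exponentially small error, before a time of order $R$.

\begin{proof}
(i) Almost surely, the set $\Phi_{n-2,n}E$ is bounded for every $n\in\ZZ$, by \eqref{mom}. It is locally equicontinuous by Proposition \ref{psmooth}, and so it is relatively compact. Let $\Omega_0$ be the set of $\omega$ for which there is an $L\in\NN$ such that $\Phi_{n-L,n}E$ is relatively compact for all $n\in\ZZ$. This set has full measure. It is measurable, because $E$ may be replaced by $\dD$. It is invariant by \eqref{cov}, because every interval of length $L+1$ contains one of the intervals $[n-L,n]$.

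For $\omega\in\Omega_0$ put
\[
\aA(\omega)=\bigcap_{n\ge1}\overline{\Phi_{-n,0}(\omega)E}.
\]
These sets decrease and are eventually compact. So they converge to $\aA(\omega)\neq\emptyset$ in the Hausdorff distance. This gives the attraction property and the measurability of $\operatorname{dist}(h,\aA)$. A continuous map commutes with decreasing intersections of compact sets. Together with \eqref{cov}, this gives the two identities. In particular $\aA(\vartheta_l\omega)\subset\Phi_{l-1,l}(\omega)E$.

(ii) By covariance it suffices to take $z=0$. We may assume that the supremum on the right equals $1$. Let $v$ be the difference of the two solutions. Proposition \ref{psmooth} gives
\[
\sup_{[l,l+1]\times Q_z}|v|\le CX_{l,z}\sum_{y\in\ZZ^d}e^{-|y-z|}\sup_{Q_y}|v(l)|.
\]
We iterate this, starting from $\sup_{Q_y}|v(0)|\le Ce^{|y|/2}$. The result is
\[
\sup_{[n-1,n]\times Q_0}|v|\le G_n:=C^{n+1}\sum_{z_0,\dots,z_{n-1}\in\ZZ^d}\ \prod_{l=0}^{n-1}X_{l,z_{l+1}}e^{-|z_{l+1}-z_l|/2},\qquad z_n=0.
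\]
The factors with even $l$ are independent, and so are those with odd $l$. By the Cauchy--Schwarz inequality, $\EE\prod_lX_{l,z_{l+1}}\le(\EE X^2)^{n/2}$. Hence $\EE G_n\le C_1^n$ with some $C_1\ge1$. Take $\lambda=\log(2C_1)$ and $Y=e^\lambda\sum_ne^{-\lambda n}G_n$.
\end{proof}

Let $T\ge0$ and $R\ge1$ be integers. Denote by $H_\eps(T,R;\omega)$ the logarithm of the least number of sets that cover $\aA(\omega)$ and have diameter at most $\eps$ in the pseudometric
\[
\max_{l=0,\dots,T}\ \sup_{[-R,R]^d}|\varphi(l,\omega,h)-\varphi(l,\omega,h')|.
\]
For $T=0$ this is the Kolmogorov $\eps$--entropy of the attractor restricted to a cube.

\begin{theorem}\label{tent}
Assume {\bf (H1)}--{\bf (H3)} with $q>1$. There is a random variable $Y$ with all moments such that, almost surely, for all $T$, $R$ and $0<\eps\le1/e$,
\[
H_\eps(T,R)\le Y\Big(T+\log\frac1\eps\Big)\Big(R+\log\frac1\eps\Big)^d.
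\]
In particular, the dimension and the topological entropy per unit volume are finite:
\[
\limsup_{\eps\to0}\limsup_{R\to\infty}\frac{H_\eps(0,R)}{R^d\log(1/\eps)}\le Y,\qquad
\sup_\eps\limsup_{R\to\infty}\limsup_{T\to\infty}\frac{H_\eps(T,R)}{TR^d}\le Y.
\]
\end{theorem}

\begin{proof}
We follow the iterated covering scheme of \cite{CE1,Zel}, but let the cost of each refinement vary from cube to cube. Put
\[
X'=1+\sup_{h\in\Phi_{-1,0}E}\ \sup_ye^{-|y|}|h(y)|,\qquad\Xi=(XX')^{d/\alpha}.
\]
The variable $\Xi$ is $\fF_{-1,1}$--measurable and has all moments.

Let $n=\lceil\log(1/\eps)\rceil$. Consider the trajectories $u(l)=\Phi_{-n-1,l}h$ with $h\in\aA(\vartheta_{-n-1}\omega)$. Their values at time $0$ fill $\aA(\omega)$. For $-n\le l\le T$ and $z\in\ZZ^d$ let
\[
W_l(z)=\exp\big((|z|_\infty-R)_+-\min(n+l,n)\big).
\]
We construct successively finer partitions $\mathcal P_l$ of the set of trajectories such that any two trajectories in the same class satisfy
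\begin{equation}\label{class}
\sup_{Q_z}|u(l)-u'(l)|\le W_l(z)\qquad\text{for all }z\in\ZZ^d.
\end{equation}
Since $W_l(z)\le\eps$ for $l\ge0$ and $|z|_\infty\le R$, we then have $H_\eps(T,R)\le\log|\mathcal P_T|$.

Let $\mathcal P_{-n-1}$ be trivial, and let $u,u'$ lie in one class of $\mathcal P_{l-1}$. Then
\[
\sup_ye^{-|y-z|}|u-u'|(l-1,y)\le CX'_{l-1,z}\min(1,W_l(z)).
\]
For $l=-n$ this holds because $W_{-n}\ge1$. For $l>-n$ we also use \eqref{class} and the inequality $W_{l-1}(y)\le e^{1+|y-z|}W_l(z)$. By Proposition \ref{psmooth},
\[
\|u(l)-u'(l)\|_{C^\alpha(Q_z)}\le\varrho_zW_l(z),\qquad\varrho_z=C(XX')_{l-1,z}\min(1,W_l(z)^{-1}).
\]
If $\varrho_z\le1$, then \eqref{class} already holds at $z$. If $\varrho_z>1$, we use the theorem of Kolmogorov and Tikhomirov \cite{KT}: a ball of radius $\varrho\ge1$ in $C^\alpha([0,1]^d)$ can be split into $\exp(C\varrho^{d/\alpha})$ sets of uniform diameter at most $1$. We subdivide the class in this way for every such $z$. Since $d/\alpha\ge1$,
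\begin{equation}\label{cost}
\log|\mathcal P_T|\le C\sum_{l=-n-1}^{T-1}\ \sum_{z\in\ZZ^d}\Xi_{l,z}\,e^{-(|z|_\infty-R-n)_+}.
\end{equation}
The sum is almost surely finite, so only finitely many subdivisions are made.

Define the maximal functions
\[
\Xi^*=\sup_{j\ge0}\frac1{(2j+1)^d}\sum_{|z|_\infty\le j}\Xi_{0,z},\qquad\Xi^{**}=\sup_{j\ge0}\frac1{2j+1}\sum_{|l|\le j}\Xi^*_{l,0}.
\]
By Wiener's dominated ergodic theorem \cite{Kre}, these maximal operators are bounded on $L^p$ for $p>1$. So $\Xi^{**}$ has all moments. The inner sum in \eqref{cost} is at most
\[
\sum_{j\ge0}e^{-j}\sum_{|z|_\infty\le R+n+j}\Xi_{l,z}\le C(R+n)^d\,\Xi^*_{l,0}.
\]
Hence $\log|\mathcal P_T|\le C(T+n)(R+n)^d\,\Xi^{**}$, and we take $Y=C\,\Xi^{**}$.
\end{proof}

Suppose now that $\Lambda$ is invariant under $L\ZZ^d$, with $L\in\NN$. Then the noise is almost surely periodic. By \eqref{cov}, $\varphi$ preserves the closed subspace $E_L$ of $L$--periodic functions. Its restriction to $E_L$ is the random dynamical system generated by \eqref{spde} on the torus of side $L$. As in Theorem \ref{tatt}, it has the attractor $\aA_L=\bigcap_n\overline{\Phi_{-n,0}E_L}\subset\aA$.

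\begin{corollary}\label{ctorus}
Almost surely, the upper box dimension of $\aA_L$ in the supremum norm is at most $CL^d$. The constant $C$ is deterministic, does not depend on $L$, and depends on $\Lambda$ only through $\kappa$ and $C_\Lambda$.
\end{corollary}

\begin{proof}
Repeat the last proof for $\aA_L$, with $T=0$ and $W_l(z)=e^{-n-l}$. By periodicity it is enough to subdivide for $z\in\{0,\dots,L-1\}^d$. So the logarithm of the number of sets of diameter $e^{-n}$ needed to cover $\aA_L$ is at most $C\sum_{l=-n-1}^{-1}\sum_z\Xi_{l,z}$. Divide by $n$, and apply the strong law of large numbers to the even and to the odd values of $l$. The limit is $CL^d\,\EE\Xi$.
\end{proof}

\section{Examples}

Space--time white noise on the line corresponds to $\Lambda=\delta_0$ and satisfies {\bf (H1)} with $\kappa=1/4$. So do its periodizations $\Lambda=\sum_j\delta_{Lj}$, with a constant independent of $L\ge1$. The Riesz kernels $\Lambda(dx)=|x|^{-b}dx$ with $0<b<\min(2,d)$ satisfy {\bf (H1)} with $\kappa=1/2-b/4$. Bounded, nonnegative covariance functions satisfy it with $\kappa=1/2$.

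\smallskip

Take $f=0$, and let $\sigma$ have bounded first and second derivatives. By Theorem \ref{trds}, the stochastic heat equation $\partial_tu=\Delta u+\sigma(u)\xi$ on $\RR^d$ generates a continuous random dynamical system for each of these noises. The same is true for systems of such equations.

\smallskip

The Allen--Cahn drift $f(u)=u-u^3$ satisfies {\bf (H2)} and {\bf (H3)} with $q=3$. So does the Ginzburg--Landau drift $f(u)=u-(1+ib)|u|^2u$ on $\mathbb C\simeq\RR^2$, for every $b\in\RR$, although for large $|b|$ it is not one--sided Lipschitz. For space--time white noise on the line, all our results apply whenever $|D\sigma(u)|\le C\la u\ra^\nu$ with $\nu<1/2$ and $D^2\sigma$ is continuous with polynomial growth. Thus $\sigma$ may grow like any power below $3/2$. A growth condition of this type was used by Salins \cite{Sal} to exclude explosion for a fixed initial condition on a bounded domain.

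\smallskip

Finally, the order $R^d\log(1/\eps)$ in Theorem \ref{tent} cannot be improved. As in the deterministic theory \cite{CE1,Zel}, this is seen from an unstable manifold. Let $m=1$ and $q>1$, and suppose that $f(u)=u$ and $\sigma(u)=0$ for $|u|\le1$. For a large $L$, choose a real Schwartz function $\psi$ such that $\hat\psi$ is supported in $B(0,1/2)$, $\psi(0)=1$, and $\psi(Lj)=0$ for $j\in\ZZ^d\setminus\{0\}$. For $t\le0$ define $\psi_t$ by $\hat\psi_t(k)=e^{t(1-|k|^2)}\hat\psi(k)$. Then $|\psi_t(x)|\le C\la x\ra^{-d-1}$, uniformly in $t\le0$. So if $\sup_j|c_j|$ is below a small constant,
\[
u(t,x)=\sum_{j\in\ZZ^d}c_j\psi_t(x-Lj)
\]
is bounded by $1$ and solves \eqref{spde} for $t\le0$. By uniqueness, almost surely $u(0)=\Phi_{-n,0}u(-n)$ for all $n$ and all finitely supported rational sequences of this kind. By continuity, $u(0)\in\aA$ for all admissible sequences. Since $u(0,Lj)=c_j$, it follows that
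\[
H_\eps(0,R)\ge cR^d\log(1/\eps)
\]
for all $R\ge1$ and all small $\eps$. In particular, this attractor has infinite box dimension.

\end{document}
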